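\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm-defi}[theorem]{Theorem-Definition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup-def}[theorem]{Setup-Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
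\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\def\git{/\!\!/}

\title[Generalized DT invariants and $E_n$]{Generalized Donaldson--Thomas Invariants of Orthogonal Sheaves and the Kac--Moody Root Systems $E_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Donaldson--Thomas invariants; good moduli spaces; Calabi--Yau fourfolds; Kac--Moody algebras}

\begin{document}

\begin{abstract}
Let $\mM_k$ be the stack of length $k$ sheaves on $\bC^4$ with an orthogonal structure. It has a good moduli space, and no change of stability removes its positive-dimensional stabilizers. We study its $K$-theoretic generalized Donaldson--Thomas invariants with $N$ tautological insertions.

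We prove that, for every $N$, the associated BPS invariants are preserved by the Weyl group of the Kac--Moody algebra $E_{N+1}$, which mixes sheaves of different lengths. A BPS invariant is nonzero exactly when its class is a root. Real roots contribute $1$, and in general the degree of the invariant is determined by the norm of the root. For $N\le 7$ we obtain the formula predicted by Hwang, Kim, Kim and Park. Nine insertions give $E_{10}$ and ten give $E_{11}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Brief historical background}
Generalized Donaldson--Thomas (DT) theory counts objects in the presence of infinite automorphism groups. On Calabi--Yau threefolds, Joyce and Song \cite{JS} did this with Hall algebras. Kiem, Li and Savvas \cite{KLS} used Kirwan blowups instead, and Savvas \cite{Sav} showed that their method needs only a good moduli space and a shifted symplectic structure. This raises a basic question: what do the points with infinite stabilizers contribute, and is there a structure that governs these contributions?

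The question is most pressing when such points cannot be avoided, as for sheaves with a symmetric self-duality (see Bu \cite{Bu} for threefolds). This paper answers it for zero-dimensional orthogonal sheaves on $\bC^4$, with arbitrary tautological insertions. Virtual structure sheaves for Calabi--Yau fourfolds are due to Oh and Thomas \cite{OT}. The corresponding problem for Quot schemes of $\bC^4$, where stabilizers are trivial, was solved by Kool and Rennemo \cite{KR} for the insertion proposed by Nekrasov and Piazzalunga.

In string theory, orthogonal sheaves describe D0-branes on an orientifold plane, and insertions describe $N$ D8-branes. Seiberg \cite{Sei} argued that the symmetry $\mathrm{Spin}(2N)$ is enlarged to $E_{N+1}$ when $N\le7$. Following instanton computations such as \cite{BFF}, Hwang, Kim, Kim and Park \cite{HKKP} proposed closed formulas for $N\le 8$ and tested them for small lengths. Indefinite algebras $E_n$ also occur in the study of $7$-branes \cite{DHIZ}, but we know of no prediction for these invariants when $N\ge9$.

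\subsection{Statement of results}
Let $V=\bC^k$ carry a nondegenerate quadratic form. An orthogonal sheaf of length $k$ on $\bC^4$ is a quadruple of commuting self-adjoint operators on $V$, and $\mM_k$ is the quotient stack of such quadruples by $O(k)$. The Calabi--Yau torus $T=\{t_1t_2t_3t_4=1\}$ acts on it. For a representation $R$ of $O(k)$, the generalized DT invariant
\[\langle R\rangle_k=(-1)^k\chi\big(\mM_k,\widehat{\mathcal O}^{\mathrm{vir}}\otimes R\big)\in\bQ(T)\]
is defined in Definition~\ref{def:inv} by pushing forward to the good moduli space. Put $\Delta=\prod_{i=1}^4(1-t_i)$. We define the \emph{BPS invariants} $\Omega_\beta$ by
\begin{equation}\label{eq:Z}
Z:=\sum_{k\ge0}x^k\Big\langle\prod_{f=1}^N\sum_{d\ge 0}(-y_f)^d\Lambda^dV\Big\rangle_k=\Exp\Big[-\frac1\Delta\sum_{\beta}\Omega_\beta\,e^\beta\Big].
\end{equation}
Here $\beta=(k;d_1,\dots,d_N)$ has \emph{level} $k>0$, and $e^\beta=x^ky_1^{d_1}\cdots y_N^{d_N}$. Only classes with $\sum d_f$ even occur. The lattice of all such integer vectors, with the form
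\begin{equation}\label{eq:form}
(\beta,\beta)=2k^2-\sum_fd_f(k-d_f),
\end{equation}
is the root lattice of $E_{N+1}$ (Subsection~\ref{sub:roots}). We take $N\ge4$; smaller values are obtained by setting variables $y_f$ to zero.

\begin{theorem*}
The following hold for every $N\ge 4$ and all classes of positive level.
\begin{enumerate}
\item \emph{[Theorem-Definition~\ref{thm:int}]} $\Omega_\beta$ is a virtual character of $SL_4$.
\item \emph{[Theorems~\ref{thm:refl}, \ref{thm:weyl}]} If $\beta$ and $\beta'$ are conjugate under the Weyl group of $E_{N+1}$, then $\Omega_\beta=\Omega_{\beta'}$.
\item \emph{[Theorems~\ref{thm:weyl}, \ref{thm:deg}]} $\Omega_\beta\ne0$ if and only if $\beta$ is a root of $E_{N+1}$. If $\beta$ is real, then $\Omega_\beta=1$. For any root, with $g=1-\frac12(\beta,\beta)$, the product $t_1^{-g}\,\Omega_\beta$ is a polynomial in $t_2,t_3,t_4$ with constant term $1$.
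\end{enumerate}
\end{theorem*}

This is a counterpart of Kac's theorem on quiver representations \cite{Kac80}, although no Dynkin diagram enters the definition of $\mM_k$. Only the subgroup $W(D_N)$ is visible geometrically. The remaining reflection says that each normalized descendent series of degree $2d$ is a polynomial in $x$ satisfying $F(x)=x^dF(1/x)$.

\subsection{Sketch of the argument}
We first stratify by the Jordan type of one operator. This writes $Z$ as a sum over partitions, resembling Hua's formula for quivers \cite{Hua}. Together with a factorization argument in the spirit of \cite{Oko,KR}, it determines $Z$ for $N=4$.

To find the hidden reflection, we add two framing vectors, with weights depending on a parameter $a$. The resulting series $\psi(a)$ has two properties.
\begin{enumerate}
\item[(i)] Its residues obey a recursion that does not involve the insertions. Hence the positive part of its Laurent expansion at $a=0$ is a fixed linear function of the remaining part.
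\item[(ii)] This expansion is obtained from $Z$ by an operator that commutes with the proposed reflection.
\end{enumerate}
We never compute the linear function in (i). Its mere existence is an overdetermined condition on $Z$, and it propagates the symmetry from $N=4$ to all $N$.

Recursions like (i) go back to Zamolodchikov \cite{Zam} and, for instantons, to Poghossian \cite{Pog}. Constraining a partition function by an auxiliary brane is an idea of Nekrasov \cite{Nek}. Our use of (i) is modeled on Baker functions \cite{SW}.

\subsection{Relation to stabilizer reduction}
The method of \cite{KLS,Sav} replaces an Artin stack by a Deligne--Mumford stack. Here we keep the Artin stack, and use its good moduli space and \'etale slices to compute. Isolated points account for the level one part of \eqref{eq:Z}. The higher levels are the corrections from colliding points, where the stabilizers become infinite, and the theorem shows that they are indexed by roots.

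Our results are equivariant and concern $\bC^4$ only. We prove identities of characters and do not construct a Lie algebra. The index of \cite{HKKP} is defined by a residue prescription, which we do not compare directly with ours.

\subsection{Layout of the paper}
The invariants are defined in \S\ref{sec:back}. Integrality and the sum over partitions are in \S\ref{sec:hua}. Properties (i) and (ii) are proved in \S\ref{sec:framed} and give the reflection in \S\ref{sec:refl}. The statements about roots follow in \S\ref{sec:roots}.

\subsection{Notation and conventions}
\begin{itemize}
\item[--] We work over $\bC$ and identify representations with their characters. A bar denotes the dual. Weights are those of coordinate \emph{functions}.
\item[--] $u=t_1^{-1}=t_2t_3t_4$, $\sigma_1=t_2+t_3+t_4$ and $\sigma_2=t_2t_3+t_2t_4+t_3t_4$. For a set of indices $S$, $\Delta_S=\prod_{i\in S}(1-t_i)$. Thus $-1/\Delta=u/((1-u)\Delta_{234})$.
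\item[--] $p_n,e_n,h_n$ are the usual symmetric functions. Square brackets denote plethystic substitution, and $\Exp[f]=\exp\sum_n p_n[f]/n$. Substitutions are made before any variable is specialized. With $y=\sum y_f$, the insertion in \eqref{eq:Z} is $\Exp[-Vy]$.
\item[--] A Laurent series is $O(u^c)$ if all its monomials have degree at least $c$ in each of $t_2,t_3,t_4$.
\end{itemize}

\section{Clifford Complexes and Their Euler Characteristics}\label{sec:back}

We fix an elementary form of equivariant localization and then use it to define the invariants.

\subsection{Localized Euler characteristics}
Let a diagonalizable group $D$ act on an affine scheme of finite type, and let $M$ be an equivariant $\bZ/2$-graded coherent sheaf. Suppose that $\tau\in D$ has finitely many fixed points on the support of $M$. Choose eigenfunctions $f_1,\dots,f_r$, with weights $\lambda_i(\tau)\ne1$, that cut out these points in the support. We set
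\[\chi_\tau(M)=\frac{\mathrm{str}\big(\tau,\,H_*(f_1,\dots,f_r;M)\big)}{\prod_i(1-\lambda_i(\tau))},\]
where $H_*$ is Koszul homology. Adjoining another such function leaves the ratio unchanged, so it is independent of choices. It is a sum of \emph{local terms}, each depending only on the completion of $M$ at a fixed point. If $D$ is a torus, we get a rational function $\chi(M)$ that is regular at every such $\tau$.

\begin{lemma}\label{lem:exp}
Let $\bC^*\to D$ be a cocharacter with coordinate $a$. Suppose $M$ is finite over a polynomial ring $A_-\otimes A_0\otimes A_+$ whose generators are eigenfunctions of negative, zero and positive $a$-weight. Let $\fm$ be the ideal of the negative generators, and assume that $\tau a$ has finitely many fixed points on the support for general $a$. Then the Laurent expansion of $\chi_{\tau a}(M)$ at $a=0$ is $\sum_n a^n\chi_\tau(H^*_\fm(M)_n)$.
\end{lemma}

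\begin{proof}
The weight spaces $H^i_\fm(M)_n$ are finite over $A_0$ and vanish for $n\ll0$, as one sees from a free resolution. Tensor $R\Gamma_\fm M\to M$ with the Koszul complex of the generators of $A_\pm$. The map becomes a quasi-isomorphism. By induction on $n$, the weight spaces are therefore supported on the part of the support of $M$ where these generators vanish. Moreover, the two sides agree after multiplication by $\prod(1-\lambda_i)$ over these generators.
\end{proof}

We compute local cohomology by stratifying, as in \cite{Tel,HL}. Along a smooth stratum with normal bundle $\mathcal N$, the local cohomology of a vector bundle $\mathcal E$ lies in degree $\operatorname{rk}\mathcal N$ and has a filtration with associated graded $\mathcal E\otimes\det\mathcal N\otimes\Sym\mathcal N$. For a stratum $G\times^HY$ with $H=L\ltimes\exp\mathfrak u$, the $G$-invariant cohomology is computed on $Y$ by the $L$-invariants of the Chevalley complex of $\mathfrak u$.

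\subsection{Local models}
\begin{setup-def}
A \emph{model} consists of a reductive group $G$, representations $X,E$ of $G\times D$, and equivariant polynomial maps $s\colon X\to E$ and $j\colon X\to E^*$ with $\langle s,j\rangle=0$. Its \emph{Clifford complex} is the $\bZ/2$-graded complex
\[\kK=\big(\bC[X]\otimes\Lambda^\bullet E^*,\ \iota_s+j\wedge\big).\]
Its cohomology is supported on the \emph{zero locus} $\{s=j=0\}$. The \emph{fixed points} of the model are those of $\tau$ on $\{s=j=0\}\git G$. If they are finite in number, its Euler characteristic with insertion $R$ is $\chi_\tau(H(\kK\otimes R)^G)$.
\end{setup-def}

This complex is due to Polishchuk and Vaintrob \cite{PV}. On schemes, it represents the virtual structure sheaf of \cite{OT} up to a twist; see \cite{KR}.

\begin{lemma}\label{lem:def}
\begin{enumerate}
\item Let $(s,j)$ vary over a smooth connected base. The sum of the local terms along an open and closed part of the fixed locus that is finite over the base is constant.
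\item Suppose $X=X_0\oplus X_1\oplus X_2$, $E=E_0\oplus X_1\oplus X_2^*$, $s=(s_0,\mathrm{id},0)$ and $j=(j_0,0,\mathrm{id})$, with $s_0,j_0$ defined on $X_0$. Then $H(\kK)=H(\kK_0)\otimes\det X_2$, with parity shifted by $\dim X_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), choose the $f_i$ on the total space. The relevant part of the Koszul homology is coherent on the base, so the supertrace on its derived fibers is constant. Part (2) is the exactness of the Koszul complex and of its dual.
\end{proof}

\subsection{Orthogonal sheaves}
Let $\fp$ and $\fg$ be the self-adjoint and skew-adjoint operators on $V$, and identify $\fg=\fg^*$ by the trace form. Given weights $w=(w_1,\dots,w_r)$, possibly with $r=0$, consider the model with $G=O(k)$ and
\begin{gather*}
X=\fp^4\oplus V^r\ni(B_1,\dots,B_4,I_1,\dots,I_r),\qquad E=\fg^3\oplus V^r,\\
s=([B_1,B_2],[B_1,B_3],[B_1,B_4],B_1I_1,\dots,B_1I_r),\\
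j=([B_3,B_4],[B_4,B_2],[B_2,B_3],0,\dots,0).
\end{gather*}
The entries of $B_i$ have weight $t_i$ and those of $I_l$ have weight $w_l$. The Jacobi identity gives $\langle s,j\rangle=0$.

The invariant functions on $X$ are generated by traces of words in the $B_i$ and by the pairings $\langle I_l,\text{word}\cdot I_{l'}\rangle$ \cite{Pro}. Suppose that no $t_i$ is a root of unity. At a fixed point all $\tr B_i^n$ vanish, so the commuting operators $B_i$ are nilpotent and all traces vanish. A fixed point is thus determined by those functions
\begin{equation}\label{eq:meson}
\langle I_l,B_2^{m_2}B_3^{m_3}B_4^{m_4}I_{l'}\rangle\quad\text{for which}\quad w_lw_{l'}t_2^{m_2}t_3^{m_3}t_4^{m_4}=1.
\end{equation}
If there are none, the origin is the only fixed point.

\begin{definition}\label{def:inv}
We set $\langle R\rangle_k^w=(-1)^kt_1^{-k(k-1)/2}\chi\big(H(\kK\otimes R)^{O(k)}\big)$, and write $\langle R\rangle_k$ when $r=0$.
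\end{definition}

\begin{lemma}\label{lem:sym}
$\langle R\rangle_k$ is symmetric in $t_1,\dots,t_4$.
\end{lemma}

\begin{proof}
For $r=0$ we have $E\oplus E^*=\fg\otimes\Lambda^2\bC^4$, and the differential is Clifford multiplication by the $SL_4$-equivariant section formed by all six commutators. Since $\det E^*$ has $T$-weight $t_1^{k(k-1)}$, the twist turns $\Lambda^\bullet E^*$ into the spinor module, on which $SL_4$ acts through the spin group. This action commutes with that of $O(k)$ up to scalars, which are trivial because $SL_4$ has no characters.
\end{proof}

\section{Integrality and a Sum over Partitions}\label{sec:hua}

Both results of this section come from singling out the operator $B_1$. The first uses its eigenvalues and the second its Jordan type.

\subsection{Integrality}
We use the following case of \cite[\S6.1, Theorem~9]{KS}. Let $\mathsf R$ be a $\lambda$-ring, and call a series \emph{admissible} if it equals $\Exp[\sum_{k>0}g_kx^k/(1-v)]$ with $g_k\in\mathsf R[v^{\pm1}]$. Then multiplying the coefficient of $x^k$ by $(-1)^kv^{-k(k-1)/2}$ preserves admissibility.

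\begin{thm-defi}\label{thm:int}
The BPS invariants $\Omega_\beta$ defined by \eqref{eq:Z} are symmetric Laurent polynomials on $T$ with integer coefficients.
\end{thm-defi}

\begin{proof}
Let $Y$ have character $y$, and put $\aA_k=H(\kK\otimes\Lambda^\bullet(V\otimes Y))^{O(k)}$ with $r=0$. For $V=V'\oplus V''$, setting all off-diagonal coordinates and odd generators to zero is a chain map. These maps make $\aA=\bigoplus\aA_k$ a cocommutative supercoalgebra, on which the functions $\pi_{i,n}=\tr B_i^n$ act as coderivations. Any tensor product of the $\aA_l$ of total degree $k$ is finite over $\bC[\pi_{i,n}:n\le k]$, since these homogeneous functions vanish simultaneously only at the origin of its support.

We claim that the coproduct is an isomorphism over the locus where $B_1|_{V'}$ and $B_1|_{V''}$ have disjoint spectra, which is \'etale over $\Sym^k\bA^1$. Over this locus we may take $B_1$ block diagonal and replace $O(V)$ by $O(V')\times O(V'')$. Then $[B_1,-]$ is invertible on off-diagonal blocks. Grade the kernel of the restriction map by the number of off-diagonal odd generators. The degree $-1$ part of the differential $\partial$ is a Koszul differential, contracted by some $h$ of degree $1$. Hence $\partial h+h\partial$ is unipotent and the kernel is acyclic. This proves the claim.

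Let $L$ be the free Lie superalgebra on $\aA_{>0}$ with reversed parity, with the differential induced by the coproduct. By the Poincar\'e--Birkhoff--Witt theorem,
\[\sum x^k\chi(\aA_k)=\Exp\Big[-\sum x^k\chi(H(L_k))\Big].\]
Here $\chi$ commutes with symmetric powers by the K\"unneth formula and Lemma~\ref{lem:exp}, applied to the cocharacter $(a^{-3},a,a,a)$.

Let $\aA^\circ$ consist of the functionals on $\aA$ that vanish on a submodule of finite colength. On finite modules this duality is exact, faithful and compatible with tensor products. The supercommutative algebra $\aA^\circ$ is graded by effective divisors on $\bA^1$, through the spectrum of $B_1$. By the claim, it is the tensor product over $p\in\bA^1$ of its parts supported at $p$. The dual of $L$ is its Harrison complex, and Harrison homology takes tensor products to direct sums. So $H(L_k)$ is supported where $B_1$ has a single eigenvalue. It is therefore finite over the ring generated by $\pi_{1,1}$ and the $\pi_{i,n}$ with $i\ne1$. Thus
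\[(1-t_1)\chi(H(L_k))\in\mathsf R:=\bZ[T][y_1,\dots,y_N]\big[(1-t_i^n)^{-1}:i\ne1,\ n\ge1\big].\]
Apply the quoted theorem over $\mathsf R$ and then set $v=t_1$. We obtain $\Omega_\beta\in\mathsf R$. By Lemma~\ref{lem:sym}, the same holds with any other index in place of $1$, so $\Omega_\beta$ has no denominator.
\end{proof}

\subsection{The sum over partitions}
Let $\nu$ be a partition with $m_n$ parts equal to $n$. Put $L_\nu=\prod_nO(m_n)$, with standard representations $M_n$, and $[n]=u^{(n-1)/2}+u^{(n-3)/2}+\dots+u^{-(n-1)/2}$. Define
\[V_\nu=\sum_nM_n[n],\qquad P_\nu=\sum_nu^{(n-1)/2}\Big(\Sym^2M_n\,[n]+\sum_{n'<n}M_nM_{n'}[n']\Big).\]
Define $\Gamma_\nu$ like $P_\nu$, with $\Lambda^2$ in place of $\Sym^2$. Both involve only nonnegative powers of $u$. Let $\Gamma^+_\nu$ be the part of $\Gamma_\nu$ with positive powers. We write $\int_{L_\nu}$ for the multiplicity of the trivial representation.

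\begin{proposition}\label{prop:hua}
As Laurent series in $t_2,t_3,t_4$,
\[\langle R\rangle_k=\sum_{|\nu|=k}u^{\sum_i\nu_i^2}\int_{L_\nu}\Exp\big[(\sigma_1+u)P_\nu-\sigma_2\Gamma_\nu-\Gamma_\nu^+\big]\,R(V_\nu).\]
\end{proposition}

\begin{proof}
If $B_1$ is nilpotent and commutes with operators that generate a nilpotent algebra, then all traces vanish. So $\{s=0\}\git O(k)$ is finite over $\fp\git O(k)\times\fp^3\git O(k)$, and its only fixed point is the origin. By Lemma~\ref{lem:def}(1) we may scale $j$ to zero. The complex is then graded by the degrees in $B_2,B_3,B_4$, and each piece is a finite complex of equivariant vector bundles on $\fp$. For now we treat $u=t_1^{-1},t_2,t_3,t_4$ as independent. By Lemma~\ref{lem:exp}, we need the invariant local cohomology along the nilpotent cone of $\fp$.

The orbits in this cone are indexed by Jordan types $\nu$. Complete a representative $\mathsf e$ to an $\mathfrak{sl}_2$-triple with $\mathsf h\in\fg$ and $\mathsf f\in\fp$, and twist the torus action by $u^{-\mathsf h/2}$ so that it fixes $\mathsf e$. The reductive part of the stabilizer is $L_\nu$. The spaces $V$, $\fp^{\mathsf f}$ and $\fg^{\mathsf f}$ have characters $V_\nu$, $P=P_\nu$ and $\Gamma=\Gamma_\nu$. The orbit contributes the integral over $L_\nu$ of $R(V_\nu)$ times three factors:
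\begin{itemize}
\item[--] $(-1)^{\dim P}\det(uP)\Exp[uP]$, from the normal space;
\item[--] $\Exp[-\Gamma^+]$, from the unipotent radical of the stabilizer;
\item[--] $\Exp[\sigma_1(\fp-u^{-1}\fg)]=\Exp[\sigma_1(P-u^{-1}\overline\Gamma)]$, from $B_2,B_3,B_4$ and $E$.
\end{itemize}
The last equality comes from the kernel and cokernel of $[\mathsf e,-]\colon\fp\to\fg$. The product is a monomial times a power series, so we may now set $u=t_2t_3t_4$. With $\gamma=\dim\Gamma$, this gives
\[\Exp[-\sigma_1u^{-1}\overline\Gamma]=(-1)^\gamma u^{-2\gamma}(\det\Gamma)^{-3}\Exp[-\sigma_2\Gamma].\]

It remains to collect the prefactors, including $(-1)^ku^{k(k-1)/2}$. The signs cancel because $\dim P=\gamma+k$. As characters of $L_\nu$, $\det P$ and $\det\Gamma$ are equal and square to $1$, so they cancel too. Let $\omega$ be the exponent of $u$ in $\det\Gamma$. The exponent in $\det P$ is $\omega+\sum\binom{\nu_i}2$. Each term $u^c$ of $P+\Gamma$ corresponds to an irreducible $\mathfrak{sl}_2$-summand of $\operatorname{End}V$ of dimension $2c+1$, so $k^2=4\omega+2\gamma+\sum\nu_i^2$. The total exponent of $u$ is therefore
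\[\tbinom k2+\Big(\gamma+k+\omega+\sum\tbinom{\nu_i}2\Big)-2\gamma-3\omega=\sum\nu_i^2.\qedhere\]
\end{proof}

The lowest power of $u$ in $\Lambda^d[n]$ is $u^{-d(n-d)/2}$. This gives the following estimate, which explains the form \eqref{eq:form}.

\begin{corollary}\label{cor:order}
The contribution of $\nu$ to the coefficient of $e^\beta$ in $Z$ is a sum of terms $O\big(u^{\sum_i(\beta_i,\beta_i)/2}\big)$. The sum is over decompositions $\beta=\sum\beta_i$ into integer vectors $\beta_i=(\nu_i;d_{1,i},\dots,d_{N,i})$ with $0\le d_{f,i}\le\nu_i$.
\end{corollary}

\begin{corollary}\label{cor:four}
For $N=4$ we have $Z=\Exp[-x(1+e_2[y]+e_4[y])/\Delta]$.
\end{corollary}

\begin{proof}
The coefficient of $x$ is immediate. For $N=4$ we have $(\beta_i,\beta_i)/2\ge\nu_i$, so the coefficient of $x^k$ in $Z$ is $O(u^k)$. Hence $\Omega_\beta=O(u^{k-1})$ in level $k$. A symmetric Laurent polynomial that is $O(u)$ vanishes, because in each of its monomials the exponent of $t_2$ exceeds that of $t_1$.
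\end{proof}

\section{The Framed Theory}\label{sec:framed}

We now establish properties (i) and (ii) of the introduction. From here on, $y$ is an infinite alphabet, so that the coefficients of $Z=Z[y]$ are symmetric functions.

Fix a very general $t\in T$ and a square root $\kappa$ of $t_2t_3$. Take two framing vectors $I_\pm$ with weights $w_\pm=\kappa a^{\pm1}$, and put
\[\psi(a)=\Exp\Big[\frac{(w_++w_-)y}{\Delta_{23}}\Big]\sum_{k\ge0}(x/t_1)^k\big\langle\Exp[-Vy]\big\rangle_k^{(w_+,w_-)}.\]
Its coefficients in $x$ and $y$ are rational functions of $a$, invariant under $a\mapsto a^{-1}$.

\subsection{Residues}
Call $a_0$ \emph{resonant of type} $(n_2,n_3,n_4)\in\bZ_{>0}^3$ if the monomial $\lambda=w_+^2t_2^{n_2-1}t_3^{n_3-1}t_4^{n_4-1}$ equals $1$ at $a_0$.

\begin{proposition}\label{prop:res}
On $\bC^*$, the coefficients of $\psi$ are regular away from the resonant points and their inverses. At a resonant point $a_0$ they have at most simple poles. The residue vanishes if $n_4>1$. If $n_4=1$, then $\psi$ is regular at $a_0t_2^{n_2}$ and
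\[\operatorname{Res}_{a=a_0}\psi=C(a_0)\,x^{n_2n_3}\,\psi(a_0t_2^{n_2}),\]
where the number $C(a_0)$ is independent of $x$ and $y$.
\end{proposition}

\begin{proof}
The regularity statements follow from \eqref{eq:meson}. Let $\tau=(t,a_0)$ be resonant, and put $r=n_2n_3n_4$ and $k'=k-r$.

\smallskip
\emph{Step 1: the residue is a local term.} The only function in \eqref{eq:meson} is
\[\mu=\langle I_+,B_2^{n_2-1}B_3^{n_3-1}B_4^{n_4-1}I_+\rangle,\]
so the fixed locus is finite over the $\mu$-line. Adjoining $\mu$ as a component of $s$ multiplies the Euler characteristic by $1-\lambda$, and the result is regular at $\tau$. By Lemma~\ref{lem:def}(1), its value there is unchanged if we adjoin $\mu-1$ instead.

Let $U=\bC[z_2,z_3,z_4]/\fa$, where $\fa=(z_2^{n_2},z_3^{n_3},z_4^{n_4})$. Pair two elements of $U$ by taking the coefficient of the socle monomial in their product. At a fixed point with $\mu=1$, the pairing $\langle f(B)I_+,g(B)I_+\rangle$ is this form, which has rank $r$. So there is no such point if $k<r$.

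If $k\ge r$ there is exactly one. It is represented by the point $\xi$ with $V=U\oplus V'$, $I_+=1\in U$ and $I_-=0$, where $B_1=0$ and the other $B_i$ act by $z_i$ on $U$ and by zero on $V'$. Its stabilizer is $O(V')$. Its orbit is closed by the Hilbert--Mumford criterion, since an invariant coisotropic subspace containing $I_+$ contains $U$. After composing with an element of $O(U)$, $\tau$ fixes $\xi$, and
\begin{equation}\label{eq:U}
U=w_+(1-t_2^{n_2})(1-t_3^{n_3})(1-t_4^{n_4})/\Delta_{234}.
\end{equation}
By Luna's theorem \cite{Luna}, we may compute the local term on a linear slice at $\xi$, with group $O(V')$.

\smallskip
\emph{Step 2: linear terms.} The slice and $E$ split into blocks $UU$, $UV'$ and $V'V'$. Vectors in $U$ and the equation $\mu-1$ belong to the first block, and vectors in $V'$ to the second. The variables $B_i'$ of the third block do not occur in linear terms.

In the block $UV'$, write $b_i\in\Hom(U,V')$ and $I'_\pm\in V'$ for the components of $B_i$ and $I_\pm$. Put $c=(b_2,b_3,b_4,I'_+,I'_-)\in V'\otimes A$, where $\dim A=3r+2$. The directions of the orbit form the image of the injective map
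\[\delta\colon\Hom(U,V')\to V'\otimes A,\qquad\delta(\phi)=(\phi z_2,\phi z_3,\phi z_4,\phi(1),0).\]
This block of $E$ is another copy of $V'\otimes A$, and in it
\[s=\delta(b_1)+B_1'c+\cdots.\]
The omitted terms are quadratic and contain $b_1$ or a $UU$ variable. The linear part $j_1$ of $j$ has components $b_iz_l-b_lz_i$. Setting $B_1'=1$ in $\langle s,j\rangle=0$ shows that the form $\langle c,j_1(\tilde c)\rangle$ is skew.

A vector $c$ lies in its kernel when the $b_i$ make $U\oplus V'$ an extension of the module $U$ by the trivial module $V'$. Letting $\fa$ act on $1+I'_+$ identifies the kernel, modulo $\im\delta$, with $\Hom_{\bC[z]}(\fa,V')\oplus V'$. Hence
\[V'\otimes A=\im\delta\oplus(V'\otimes A_0)\oplus(V'\otimes A_2),\]
where $A_0$ lies in the kernel and has the four weights
\[w'=(w_+t_2^{n_2},\ w_+t_3^{n_3},\ w_+t_4^{n_4},\ w_-).\]
The skew form is nondegenerate on $A_2$, so its $2r-2$ weights come in pairs with product $t_1^{-1}$. The linear part of $(s,j)$ in this block is thus as in Lemma~\ref{lem:def}(2), with $X_0=V'\otimes A_0$, $X_1=\{b_1\}$ and $X_2=V'\otimes A_2$.

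The linear part in the block $UU$ also has this form. Take for $X_1$ the $B_1$ directions and the direction that scales $I_+$. The linear part of $j$ vanishes on them, and that of $s$ maps them isomorphically onto its image. Here $X_0$ consists of the vectors $I_-\in U$ and the first order deformations of $(U,B,I_+)$ that satisfy all the equations. Since $I_+$ is cyclic, such a deformation has $B_1=0$ and is determined by the pairings $\langle I_+,f(B)I_+\rangle$. As $\mu$ is held constant, $\tau$ fixes no nonzero vector of this $X_0$. We choose $E_0$ to contain the target $U$ of $B_1I_-$.

\smallskip
\emph{Step 3: degeneration.} Assign degree $2$ to the $B_i'$, degree $3$ to both spaces $X_0$, and degree $4$ to the remaining variables. Assign degree $4$ to all components of $s$ and $j$, except that the components along $E_0$ in the block $UV'$ get degree $5$ for $s$ and degree $3$ for $j$. Dual components have degrees adding up to $8$, so rescaling gives a family of models over $\bA^1$. Its central fiber is the product of
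\begin{itemize}
\item[--] the model for $V'$ with four framing vectors of weights $w'$;
\item[--] the linear terms found in Step 2;
\item[--] the spaces $X_0,E_0$ of the block $UU$, with $s=j=0$.
\end{itemize}
Every product of two of the weights $w'$ is a monomial in $t_2,t_3,t_4$ with some positive exponent. By \eqref{eq:meson}, the origin is the only fixed point of the central fiber. It is isolated in the slice, so the zero section is open and closed in the fixed locus of the family. Lemma~\ref{lem:def} applies.

The space $V'\otimes A_2$ has even dimension and contributes $t_1^{(r-1)k'}$, with trivial $O(V')$-action. The twist in Definition~\ref{def:inv} contributes $t_1^{-rk'}$. Hence, at $a_0$,
\begin{equation}\label{eq:res}
(1-\lambda)\big\langle\Exp[-Vy]\big\rangle_k^{(w_+,w_-)}=C\,t_1^{-k'}\Exp[-Uy]\,\big\langle\Exp[-V'y]\big\rangle_{k'}^{w'},
\end{equation}
where $C$ depends only on the block $UU$. It contains the factor $\det(1-w_-t_1U)$, from the equation $B_1I_-$. Since $w_+w_-t_1t_4=1$, this factor vanishes if $n_4>1$.

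\smallskip
\emph{Step 4: the case $n_4=1$.} Now the last two framing vectors $I,\tilde I$ have weights with product $t_1^{-1}$. We may therefore replace their equations by
\[s=\epsilon_1(B_1I,B_1\tilde I),\qquad j=\epsilon_2(\tilde I,-I).\]
This is a model because $B_1$ is self-adjoint. For $(\epsilon_1,\epsilon_2)\ne0$ its only fixed point is the origin. Moving from $(1,0)$ to $(0,1)$, Lemma~\ref{lem:def} removes these two vectors and produces a factor $t_1^{k'}$, which cancels the one in \eqref{eq:res}.

The remaining weights $w'_+=w_+t_2^{n_2}$ and $w'_-=w_+t_3^{n_3}$ are those of the point $a_0t_2^{n_2}$. Finally, \eqref{eq:U} reads $U=(w_++w_--w'_+-w'_-)/\Delta_{23}$. So $\Exp[-Uy]$ converts the exponential prefactor of $\psi(a_0)$ into that of $\psi(a_0t_2^{n_2})$.
\end{proof}

\begin{corollary}\label{cor:small}
There is a $\bC[[x]]$-submodule $\lL\subset\bC((a))[[x]]$ that contains the expansion at $a=0$ of every $y$-coefficient of $\psi$ and satisfies $\lL\cap a\,\bC[[a,x]]=0$.
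\end{corollary}

\begin{proof}
Take the series in $\bC(a)[[x]]$ that are invariant under $a\mapsto a^{-1}$ and satisfy the conclusions of Proposition~\ref{prop:res}. The lowest nonzero $x$-coefficient of such a series has no poles in $\bC^*$. It is a Laurent polynomial invariant under $a\mapsto a^{-1}$, so it cannot vanish at $a=0$.
\end{proof}

\subsection{The expansion at $a=0$}
Put $\widetilde Z[y]=\Exp[-e_2[y]/\Delta]\,Z[y]$.

\begin{proposition}\label{prop:exp}
There are linear functionals $\ell_n$ on the characters of $GL_n$, independent of $a,x,y$ and with $\ell_0=1$, and a series $q(a)\in1+a\bC[[a]]$, such that the expansion of $\Exp[-e_2[y]/\Delta]\,\psi(a)$ at $a=0$ is
\[q(a)\sum_{n\ge0}(x^2a^8)^n\,\ell_n\Big(\Exp\Big[\frac ya\Big(\frac\kappa{\Delta_{23}}-\overline\uU\Big)\Big]\,\widetilde Z\big[y+a(\Delta\,\uU-\kappa\Delta_{14})\big]\Big).\]
Here $\uU$ is the standard representation of $GL_n$.
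\end{proposition}

\begin{proof}
The generating invariants of negative $a$-weight are $\langle I_-,\text{word}\cdot I_-\rangle$. They vanish exactly when the subspace $P\subset V$ generated by $I_-$ under the $B_i$ is isotropic. By Lemma~\ref{lem:exp}, we need the local cohomology along this locus. We stratify it by $n=\dim P$, and put $k'=k-2n$.

The stratum is $O(k)\times^HY$. Here $H$ is the stabilizer of an isotropic $n$-plane $P$, with Levi factor $GL_n\times O(k')$, and $Y$ is the smooth variety of $(B,I_\pm)$ such that the $B_i$ preserve $P$ and $I_-$ generates it. Twist the action by the center of $GL_n$ so that $I_-$ is fixed. Then
\[V=a\,\uU+V'+a^{-1}\overline\uU.\]
The $a$-fixed part of $Y$, modulo $GL_n$, is $Y_n\times\fp(V')^4$, where $Y_n$ is a vector bundle over the noncommutative Hilbert scheme. The other coordinates on $Y$, the normal bundle and the dual of the nilradical of $H$ all have positive $a$-weights.

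In each $a$-weight we thus obtain a finite filtration. Its graded pieces are products of a Clifford complex on $Y_n$ with the unframed complex for $V'$, twisted by classes of representations of the Levi factor. The variety $Y_n$ is projective over its affine quotient. On the image of the zero locus in that quotient only the origin is fixed, by the argument for \eqref{eq:meson} and because $w_+w_-=t_2t_3$. So the Euler characteristic on $Y_n$ is a linear functional on characters of $GL_n$, independent of $k$.

We compute the twisting class. Put $\alpha=t_1+\sigma_1$ and $\alpha'=1+t_1\sigma_1$. Both have rank $4$, their determinants are $1$ and $t_1^2$, and $\alpha'+\overline{\alpha'}-\alpha-\overline\alpha=\Delta$. The virtual character $X^*-E^*-\fg^*$ is
\[\Theta=\alpha\Sym^2V-\alpha'\Lambda^2V+\kappa(a+a^{-1})(1-t_1)V.\]
Let $\Theta^\pm$ be its parts of positive and negative $a$-weight. The twisting class is the insertion times
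\[(-1)^{\operatorname{rk}\Theta^-}(\det\Theta^-)^{-1}\Exp\big[\Theta^++\overline{\Theta^-}\big].\]
Put $\eta=a(\Delta\,\uU-\kappa\Delta_{14})$. We have
\[\kappa(1-t_1)+\kappa^{-1}(1-t_1^{-1})=\kappa\Delta_{14},\qquad p_2[\Delta]/\Delta=\alpha+\overline\alpha+\alpha'+\overline{\alpha'},\]
and therefore
\begin{align*}
\Theta^++\overline{\Theta^-}&=-V'\eta+a^2\big((\alpha+\overline\alpha)\Sym^2\uU-(\alpha'+\overline{\alpha'})\Lambda^2\uU+\kappa\Delta_{14}\,\uU\big)\\
&=-V'\eta-e_2[\eta]/\Delta+a^2h_2[\kappa\Delta_{14}]/\Delta.
\end{align*}
Let $q(a)$ be the plethystic exponential of the last summand.

The part of $\Theta^-$ of weight $a^{-1}$ has rank $0$ and determinant $t_1^{-(2n+1)k'}$. This cancels the factor $t_1^{-2nk'}$ from Definition~\ref{def:inv} and the factor $t_1^{-k'}$ in $\psi$. The part of weight $a^{-2}$ has rank $4n$. It contributes $a^{8n}$ times a character of $GL_n\times T$. We absorb this character, and the remaining constants depending only on $n$, into $\ell_n$.

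Finally,
\[\frac{(w_++w_-)y}{\Delta_{23}}-Vy=\frac ya\Big(\frac\kappa{\Delta_{23}}-\overline\uU\Big)-\frac{\eta y}\Delta-V'y.\]
Summing over $k'$ gives $Z[y+\eta]$. The proposition follows from $e_2[y+\eta]=e_2[y]+\eta y+e_2[\eta]$.
\end{proof}

\section{The Hidden Reflection}\label{sec:refl}

The two results of \S\ref{sec:framed} are combined here by an induction on degree. The inductive step rests on a lemma about symmetric functions.

\subsection{A rigidity lemma}
Let $Y$ be an alphabet, write $h_n=h_n[Y]$, and put $\theta=-t_2t_3\Delta_{14}/\Delta_{23}$.

\begin{lemma}\label{lem:rigid}
Let $t$ be very general and let $f$ be a homogeneous symmetric function of degree $m\ge5$. Suppose that, for $1\le i\le m$, the coefficient of $a^i$ in $\Exp[Y/a]\,f[Y+a\theta]$ is a scalar multiple of $h_{m-i}$. Then $f$ is a scalar multiple of $p_m$.
\end{lemma}

\begin{proof}
This is a statement about the rank of a linear system, so we may work over $\bQ(t_1,t_2,t_3)$. The function $p_m$ is a solution. Suppose there is another one. We may assume that its $p_m$-coefficient is zero and that it is regular and nonzero along $t_1=1$. There we have
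\[p_n[\theta]=(1-t_1)\,n/b_n+O\big((1-t_1)^2\big),\qquad b_n=\frac{(1-t_2^n)(1-t_3^n)}{1-t_2^nt_3^n}.\]
Divide the positive powers of $a$ by $1-t_1$ and set $t_1=1$. Writing $\partial_n=n\,\partial/\partial p_n$, we find scalars $\gamma_i$ with
\[\Exp[Y/a]\sum_nb_n^{-1}a^n\partial_nf\equiv\sum_{i=1}^m\gamma_ih_{m-i}a^i\]
modulo nonpositive powers of $a$. Define a functional $\ell$ on polynomials of degree less than $m$ in a variable $v$ by $\ell(v^i)=\gamma_{m-i}$. Multiplying by $\Exp[-Y/a]$ gives
\begin{equation}\label{eq:grad}
\partial_nf=b_n\,\ell\big(h_{m-n}[(v-1)Y]\big).
\end{equation}
Put $\ell'(\phi)=\ell((v-1)\phi)$ for $\deg\phi\le m-2$, and $\phi_n=b_1(1+v+\dots+v^{n-1})-b_n$. The identity $\partial_1\partial_nf=\partial_n\partial_1f$ becomes
\[\ell'\big(\phi_n\cdot h_{m-n-1}[(v-1)Y]\big)=0\qquad(2\le n\le m-1).\]
For $r\ge1$, the coefficients of $h_r[(v-1)Y]$ include nonzero multiples of $(v-1)^i(v^{r-i}-1)$ for $0\le i<r$. So they span all multiples of $v-1$ of degree at most $r$.

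Take $n=2$, and let $v_0=b_2/b_1-1\ne1$ be the root of $\phi_2$. Then $\ell'$ kills all multiples of $(v-1)(v-v_0)$, so it is a combination of the evaluations at $1$ and $v_0$.

Take $n=3$. As $m\ge5$, $\ell'$ kills $(v-1)\phi_3$. We have $\phi_3(v_0)\ne0$, since for $t_2=t_3$
\[\frac{\phi_3(v_0)}{b_1}=\frac{3+b_1^4}{(1+b_1^2)^2}-\frac{3+b_1^2}{1+3b_1^2}.\]
So evaluation at $v_0$ does not occur.

Take $n=m-1$. Then $\ell'$ kills $\phi_{m-1}$, and $\phi_{m-1}(1)=(m-1)b_1-b_{m-1}\ne0$. Thus $\ell'=0$. By \eqref{eq:grad}, $\partial_nf=0$ for $n<m$, so $f=0$ at $t_1=1$. This is a contradiction.
\end{proof}

\subsection{The functional equation}
By Corollary~\ref{cor:four}, $Z[0]=\Exp[-x/\Delta]$. Write
\[F=\widetilde Z[y]/Z[0]=\sum_{d\ge0}F_d,\]
with $F_d$ of degree $2d$ in $y$. Odd degrees do not occur, because $-1\in O(k)$ acts trivially on $\kK$.

\begin{theorem}\label{thm:refl}
Each $F_d$ is a polynomial in $x$, and $F_d(x)=x^dF_d(1/x)$.
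\end{theorem}

\begin{proof}
It suffices to treat very general $t$. Let $\pP_d\subset\bC[[x]]$ be the space of polynomials with $\phi(x)=x^d\phi(1/x)$. Then $\pP_d\pP_e\subset\pP_{d+e}$ and $x^2\in\pP_4$. Say that a series in $y$ and $a$ has \emph{type} $d$ if all its coefficients lie in $\pP_d$. We show by induction that $F_d$ has type $d$.

In four variables, Corollary~\ref{cor:four} gives
\begin{equation}\label{eq:F4}
F=\Exp\big[-((1+x)e_2[y]+xe_4[y])/\Delta\big].
\end{equation}
This settles $d\le2$. Let $d\ge3$.

Let $\Psi$ be the series of Proposition~\ref{prop:exp} divided by $q(a)Z[0]$. Its $y$-coefficients lie in $\lL'=q^{-1}\lL$, and $\lL'\cap a\,\bC[[a,x]]=0$. Write $\Psi=\sum_{e\ge0}\Psi_e$, with $\Psi_e$ of total degree $2e$ in $(y,a)$. In the alphabet $Y=\kappa y/\Delta_{23}$ we have $\Psi_0=\Exp[Y/a]$ and
\begin{equation}\label{eq:Psi}
\Psi_e=\Exp[Y/a]\,F_e[Y+a\theta]+\sum_{n\ge1}x^{2n}D_n(F_{e-4n}),
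\end{equation}
where the $D_n$ are linear operators independent of $x$. By induction, $\Psi_e$ has type $e$ for $e<d$, and for $e=d$ the last sum has type $d$.

For each $n\ge0$, choose a functional on symmetric functions of degree $n$ that sends $h_n$ to $1$. Applying it to the part of $\Psi$ of degree $n$ in $y$ gives an element
\[\varphi_n=a^{-n}\sum_{e\ge0}r_{n,e}a^{2e}\in\lL',\qquad r_{n,0}=1,\]
with $r_{n,e}\in\pP_e$ for $e<d$. An element of $\lL'$ is determined by its nonpositive powers of $a$. Subtracting these one at a time, we get $\Psi=\sum_{n,e}c_{n,e}\varphi_n$, where $c_{n,e}$ is a symmetric function of degree $n+2e$ over $\bC[[x]]$ and $c_{n,0}=h_n$. In total degree $2e$, this says
\[\Psi_e=\sum_{n\ge0}\ \sum_{e'+e''=e}c_{n,e'}\,r_{n,e''}\,a^{2e''-n}.\]
The coefficient of $a^{-n}$ shows inductively that $c_{n,e}$ has type $e$ for $e<d$.

Now take $e=d$ and apply any linear functional on $\bC[[x]]$ that kills $\pP_d$. The terms with $0<e'<d$ vanish. The terms with $e'=d$ contain no positive power of $a$. The terms with $e'=0$ are scalar multiples of $h_na^{2d-n}$. By \eqref{eq:Psi}, the image $f$ of $F_d$ satisfies the hypothesis of Lemma~\ref{lem:rigid}, so it is a multiple of $p_{2d}$. But $F_d$ vanishes when $y$ is a single variable, by \eqref{eq:F4}. Hence $f=0$, and $F_d$ has type $d$.
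\end{proof}

\section{BPS Invariants and the Roots of $E_{N+1}$}\label{sec:roots}

We return to $N\ge4$ variables and complete the proof of the main theorem.

\subsection{Weyl invariance}\label{sub:roots}
Let $\varepsilon_f$ be the class with $e^{\varepsilon_f}=y_f$. For $\beta=(k;d_1,\dots,d_N)$, put $d=\frac12\sum d_f$. The vectors
\[\alpha_0=(1;0,\dots,0),\qquad\alpha_1=\varepsilon_1+\varepsilon_2,\qquad\alpha_{f+1}=\varepsilon_{f+1}-\varepsilon_f\quad(1\le f<N)\]
have the Cartan matrix of $E_{N+1}$ under \eqref{eq:form}, with branch node $\alpha_3$. We have
\begin{equation}\label{eq:coef}
\beta=k\alpha_0+d\alpha_1+(d-d_1)\alpha_2+\sum_{f\ge3}(d_f+\dots+d_N)\alpha_f.
\end{equation}
The reflection $s_0$ in $\alpha_0$ replaces $k$ by $d-k$. The other simple reflections generate $W(D_N)$. This group permutes the $d_f$ and replaces an even number of them by $k-d_f$.

Let $K$ be the set of nonzero $\beta$ with nonnegative coefficients, connected support, and $(\beta,\alpha_i)\le0$ for all $i$. By \cite[Theorem~5.4]{Kac}, the positive imaginary roots are the conjugates of elements of $K$. By \eqref{eq:coef}, $K$ is given by
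\[k>0,\qquad d_1\ge\dots\ge d_N\ge0,\qquad d_1+d_2\le k,\qquad\textstyle\sum d_f\ge4k.\]

Extend $\Omega$ to the whole lattice as follows. In level zero, let it be $1$ on the roots of $D_N$ and $0$ elsewhere. In negative level, let $\Omega_\beta=\Omega_{-\beta}$.

\begin{theorem}\label{thm:weyl}
The function $\Omega$ is invariant under $W(E_{N+1})$. It equals $1$ on real roots and vanishes outside the set of roots.
\end{theorem}

\begin{proof}
We have $\Lambda^{k-i}V=\Lambda^iV\otimes\det V$ and $(\det V)^2=1$. So $Z$, and hence $\Omega$, is invariant under $W(D_N)$. Next, $F=\Exp[-\Delta^{-1}\sum_{d>0}\Omega_\beta e^\beta]$. Theorem~\ref{thm:refl} gives invariance under $s_0$ for $d>0$, and so for $d<0$. For $d=0$, the support of $\Omega$ consists of $\pm\alpha_0$ and of vectors fixed by $s_0$. This proves invariance. The value on real roots follows.

Suppose that $\Omega_\beta\ne0$, that $\beta$ has positive level, and that $\beta$ is not a real root. Then its orbit contains neither $\alpha_0$ nor a vector of level zero. A vector of the orbit with positive level has $d>0$, and $\Omega$ vanishes where $d>0$ and $k<0$. So the whole orbit has positive level. Choose an element of least level that is antidominant for $D_N$. By minimality it pairs nonpositively with $\alpha_0$, and its $d_f$ are nonnegative. It therefore lies in $K$.
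\end{proof}

\begin{corollary}
For $N\le7$ we have $Z=\Exp[-\Delta^{-1}\sum_\beta e^\beta]$, summed over the roots of $E_{N+1}$ of positive level.
\end{corollary}

This is the formula proposed in \cite{HKKP}. For $E_8$ there are $64$ roots of level one and $14$ of level two.

\subsection{Imaginary roots}
To show that every imaginary root occurs, we find the dominant term of the sum over partitions, as was done for character varieties in \cite{HLRV}. Put $\delta=(2;1^8,0,\dots,0)$ if $N\ge8$.

\begin{lemma}\label{lem:ineq}
Let $\beta\in K$ not be a multiple of $\delta$. Let $\beta=\beta_0+\dots+\beta_r$ with $r\ge1$, where $\beta_i=(n_i;d_{1,i},\dots,d_{N,i})$, $n_0\ge n_i>0$ and $0\le d_{f,i}\le n_i$. Let $j_1,\dots,j_r\ge0$. Assume either that $n_0\le k/2$, or that $d_{1,i}\le j_i+\sum_{f\ge2}d_{f,i}$ for all $i\ge1$. Then
\[\sum_{i\ge0}(\beta_i,\beta_i)+\sum_{i\ge1}j_i(n_0-n_i)>(\beta,\beta).\]
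\end{lemma}

\begin{proof}
If $d_1\le k/2$, put $\lambda=1$. Otherwise put $\lambda=2(k-d_1)/k<1$, and replace $d_1$ by $k-d_1$ and each $d_{1,i}$ by $n_i-d_{1,i}$. This changes no norm. In both cases we now have $d_f\le\lambda k/2$ and $\sum d_f\ge(3+\lambda)k$.

Put $S=k^2-\sum n_i^2$, $k'=k-n_0$ and $D_i=\sum_fd_{f,i}$. The difference of the two sides is
\[-2S+\sum_fg_f+\sum_ij_i(n_0-n_i),\qquad g_f=d_f(k-d_f)-\sum_id_{f,i}(n_i-d_{f,i}).\]
For $d_f>0$, put $\rho_i=d_{f,i}/d_f$. Then
\[g_f/d_f=k-\sum\rho_in_i-d_f\Big(1-\sum\rho_i^2\Big).\]
We also have the identity
\[k-\sum\rho_in_i-\frac k2\Big(1-\sum\rho_i^2\Big)=\frac S{2k}+\frac k2\sum\Big(\rho_i-\frac{n_i}k\Big)^2.\]
Together they give $g_f/d_f\ge\lambda S/2k+(1-\lambda)\big(k'+\sum\rho_i(n_0-n_i)\big)$. Summing over $f$, the difference is at least
\[(1-\lambda)\Big(3kk'-2S+\sum_{i\ge1}(D_i+j_i)(n_0-n_i)\Big)+\lambda(1-\lambda)\Big(kk'-\frac S2\Big).\]

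Suppose $\lambda<1$. Since $S<k'(k+n_0)$, the second bracket is positive, and so is the first if $n_0\le k/2$. Otherwise the hypothesis says that $D_i+j_i\ge n_i$. The first bracket is then at least $k'^2+\sum_{i\ge1}n_i^2>0$.

Suppose $\lambda=1$. The difference is nonnegative. If it vanishes, then $\sum d_f=4k$, and for each nonzero $d_f$ we have $\rho_i=n_i/k$ and hence $d_f=k/2$. So $\beta$ would be a multiple of $\delta$.
\end{proof}

\begin{theorem}\label{thm:deg}
Let $\beta$ be a root of positive level and $g=1-\frac12(\beta,\beta)$. Then $t_1^{-g}\Omega_\beta$ is a polynomial in $t_2,t_3,t_4$ with constant term $1$.
\end{theorem}

\begin{proof}
We must show that $-\Omega_\beta/\Delta$ is $u^{(\beta,\beta)/2}$ times a power series with constant term $1$. We use induction on $k$, for all $N$ at once. Real roots are covered by Theorem~\ref{thm:weyl}. An imaginary root is conjugate to an element of $K$ of no greater level, so we may assume $\beta\in K$.

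For multiples of $\delta$, take $N=8$. Every $\beta_i$ in Corollary~\ref{cor:order} then has nonnegative norm, and the norm vanishes only for multiples of $\delta$. Each partition into even parts has constant term $1$. Hence $Z$ is a power series that equals $\prod_n(1-e^{n\delta})^{-1}$ at $t_2=t_3=t_4=0$. The claim follows.

Now let $\beta$ be any other element of $K$, and let $Z_\beta$ be the coefficient of $e^\beta$ in $Z$. Call a term \emph{negligible} if it is $O(u^c)$ for some $c>(\beta,\beta)/2$. By induction and \eqref{eq:Z}, $Z_\beta+\Omega_\beta/\Delta$ is a sum of terms $O(u^{\sum(\beta_i,\beta_i)/2})$, over decompositions of $\beta$ into at least two roots of positive level. By \eqref{eq:coef}, every positive root satisfies
\begin{equation}\label{eq:pos}
d_1\le d_2+\dots+d_N.
\end{equation}
So these terms are negligible, by Lemma~\ref{lem:ineq} with $j_i=0$.

We evaluate $Z_\beta$ by Proposition~\ref{prop:hua}. The partition $(k)$ contributes $u^{(\beta,\beta)/2}$ times a series with constant term $1$. Partitions with all parts at most $k/2$ are negligible, by Corollary~\ref{cor:order} and Lemma~\ref{lem:ineq}.

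The other partitions must be grouped, because their lowest terms can cancel. Fix the largest part $n_0$, with $k/2<n_0<k$, and write $\nu=(n_0,\nu')$. The cross term in both $P_\nu$ and $\Gamma_\nu^+$ is $u^{(n_0-1)/2}M_{n_0}V_{\nu'}$. So the integrand for $\nu$ is the product of those for $(n_0)$ and $\nu'$ with
\[\Exp\big[-\Delta_{234}\,u^{(n_0-1)/2}M_{n_0}V_{\nu'}\big].\]
The part of degree $j$ of this factor is $u^{j(n_0-1)/2}$ times a combination of products of exterior powers of $V_{\nu'}$, of total degree $j$, with polynomial coefficients. Summing over $\nu'$ therefore gives coefficients of $Z$ in level $k-n_0$, with additional variables $y_f$ of total degree $j$.

By induction, these coefficients are sums of terms $O(u^{\sum(\gamma_i,\gamma_i)/2})$, where the $\gamma_i$ are roots of positive level $n_i$ in the larger root system. Let $\beta_i$ be $\gamma_i$ with the additional entries deleted, and let $j_i$ be the sum of those entries. Then $\sum j_i=j$ and
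\[(\gamma_i,\gamma_i)\ge(\beta_i,\beta_i)-j_i(n_i-1).\]
Including the part $n_0$, with class $\beta_0$, each term is $O(u^c)$ with
\[2c=\sum_{i\ge0}(\beta_i,\beta_i)+\sum_{i\ge1}j_i(n_0-n_i).\]
Inequality \eqref{eq:pos} for the $\gamma_i$ is the second hypothesis of Lemma~\ref{lem:ineq}. So all these terms are negligible.
\end{proof}

\begin{exam}
For $\beta=\delta$, the partition $(2)$ contributes $(1+u)^8\Exp[(\sigma_1+u)(1+u)]$, and all other terms are $O(u^2)$. Hence $\Omega_\delta=t_1+8+\sigma_1+O(u)$. By symmetry,
\[\Omega_\delta=8+t_1+t_2+t_3+t_4.\]
For $N\ge9$, the orbit of $\delta$ contains classes of arbitrarily large level, and all of them have this BPS invariant.
\end{exam}

\begin{remark}
Let $A=\bC[z_1,\dots,z_4]$. Then $\Omega_\delta/\Delta$ is the character of $A^8\oplus\Omega^1_A$, which is the $\delta$ root space of the universal central extension of $\mathfrak e_8\otimes A[v^{\pm1}]$. It is natural to ask whether every $\Omega_\beta/\Delta$ is the character of a root space of a Lie algebra of type $E_{N+1}$ over $A$. We do not prove this.
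\end{remark}

\end{document}
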